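\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eop}{\hfill\rule{3mm}{3mm}}
\newcommand{\step}[1]{\medskip\noindent{\it #1}}

\begin{document}
\title{On the fundamental group in extensions of Myers' theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M$ be a compact Riemannian manifold of dimension $n\ge3$, and write
$\rho(x)$ for the least eigenvalue of its Ricci tensor at $x$. Suppose that
$\gamma\Delta-\rho\le0$ for some $0\le\gamma<\frac{n-1}{n-2}$. Then $\pi_1(M)$
has a nilpotent subgroup whose index, nilpotency class and number of generators
are bounded in terms of $n$ and $\gamma$ alone. The case $\gamma=0$ is the
theorem of Kapovitch and Wilking on nonnegative Ricci curvature, and the
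threshold $\frac{n-1}{n-2}$ cannot be raised. We give an application to stable
minimal hypersurfaces.
\end{abstract}

By Myers' theorem, a compact manifold of positive Ricci curvature has finite
fundamental group. Elworthy and Rosenberg \cite{ER} studied the weaker
hypothesis $\Delta-\rho<0$, where $\rho$ is the least eigenvalue of the Ricci
tensor, and X.-M. Li \cite{Li} proved that it still forces $\pi_1$ to be finite.
See also Carron and Rose \cite{CR}. Antonelli and Xu obtained finiteness from
$\gamma\Delta-\rho<0$ for all $\gamma\le\frac{n-1}{n-2}$ \cite{AX1}, and showed
that free groups of every rank occur for larger $\gamma$ \cite{AX2}. These
results do not say which finite groups occur in a given dimension. For
$\Ric\ge0$, Kapovitch and Wilking \cite{KW}, in their solution of a conjecture
of Gromov, found a subgroup of index at most $C(n)$ having a central series with
at most $n$ cyclic factors. For $\gamma<\frac1{n-2}$ one can reduce to their
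theorem, by the conformal change of \cite{CMT} and the warped products of
\cite{Lott}. But their proof rests on the splitting theorem, which fails for
$\gamma\ge\frac4{n-1}$ \cite{APX}, and so fails under Li's hypothesis when
$n\ge5$. We obtain a nilpotent subgroup of bounded index and class for every
$\gamma<\frac{n-1}{n-2}$, using neither splitting nor limit spaces.

The proof shows that short loops stay short along most geodesics of a conformal
metric, and that short loops of very different lengths are nearly orthogonal.
The conformal metric goes back to Shen and Ye \cite{SY}, and the parametrisation
of its geodesics is that of Wylie and Yeroshkin \cite{WY}. The idea of moving
small balls by gradient flows comes from \cite{CN} and \cite{KW}, and the
orthogonality is an averaged form of Gromov's short basis argument \cite{Gr}.

\vskip 20pt

Manifolds are connected and without boundary, and $n\ge3$. The condition
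$\gamma\Delta-\rho\le0$ means that $\int(\gamma|\nabla f|^2+\rho f^2)\ge0$ for
all $f$, and $\gamma\Delta-\rho<0$ means that this form is positive definite.
Put $\kappa=\frac{n-1}{n-2}$ and fix $0\le\gamma<\kappa$. The letters $c,C$
denote positive constants depending only on $n$ and $\gamma$, and $a\asymp b$
means $cb\le a\le Cb$.

Let $(M,g)$ be compact with $\gamma\Delta-\rho<0$. Choose a smooth
$\rho_0\le\rho$ with $\gamma\Delta-\rho_0<0$, and put
$\sigma=(\gamma+\kappa)/2$ and $\alpha=2\sigma/(n-1)<2$. For a constant
$\Lambda>0$ the equation
\begin{equation}\label{eq:u}
-\sigma\Delta u+\rho_0u=\Lambda u^{\alpha-1}
\end{equation}
has a smooth positive solution, since small and large multiples of the ground
state of $-\sigma\Delta+\rho_0$ are sub- and supersolutions. Set
$$\tilde g=u^{2\sigma}g,\qquad w=\frac\sigma\kappa\log u,\qquad v=e^{2w},$$
$$dm=u^{2\sigma}d\mathrm{vol}_g=e^{-(n-1)w}d\mathrm{vol}_{\tilde g},\qquad
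d\mu=v^{-1}dm=u^\alpha d\mathrm{vol}_g.$$
We divide both measures by the same constant, so that $\mu$ has mass one. From
here to the end of the proof of Theorem \ref{th:1}, distances, derivatives and
curvatures refer to $\tilde g$, except for $\rho$. Balls are closed, and
$m(x,r)=m(B(x,r))$. The operator $L=v(\Delta-(n-1)\nabla w\cdot\nabla)$
satisfies $\int f_1Lf_2\,d\mu=-\int\langle\nabla f_1,\nabla f_2\rangle dm$.

Multiplying (\ref{eq:u}) by $u$ and integrating gives
\begin{equation}\label{eq:energy}
(\sigma-\gamma)\int|\nabla u|^2dm\le\Lambda.
\end{equation}
Let $\cR=\Ric+(n-1)(\nabla^2w+dw\otimes dw)$. By the formula for a conformal
change,
$$\Ric_g-\sigma\frac{\Delta_gu}u\,g
=\cR+\kappa\,dw\otimes dw-\frac{\kappa^2}\sigma|\nabla w|^2\tilde g.$$
As $\sigma<\kappa$, equation (\ref{eq:u}) gives
\begin{equation}\label{eq:R}
\cR\ge\kappa\left(|\nabla w|^2\tilde g-dw\otimes dw\right)
+\left(c|\nabla w|^2+\frac\Lambda{u^2v}\right)\tilde g>0.
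\end{equation}

In polar coordinates about a point write $dm=J^{n-1}dr\,d\theta$, and on each
ray put $ds=dr/v$, so that $d\mu=J^{n-1}ds\,d\theta$. The usual inequality
$(e^wJ)_{rr}\le-\frac1{n-1}\Ric(\partial_r,\partial_r)e^wJ$ becomes
\begin{equation}\label{eq:J}
J_{ss}\le-\frac{v^2}{n-1}\,\cR(\partial_r,\partial_r)\,J.
\end{equation}
So $J$ is concave in $s$ up to the cut point. Almost every pair $x,y$ is joined
by a unique minimising segment $[x,y]$. Denote its $s$-length by $S(x,y)$, its
point with $s=tS(x,y)$ by $[x,y]_t$, and the part where $t\ge\frac12$ by
$[x,y]^+$. Integrals over segments are taken with respect to arc length. We
shall need five facts.

\medskip\noindent{\bf (A)} Concavity gives $Ld(x,\cdot)\le(n-1)/S(x,\cdot)$ in
the sense of distributions, and $J(ts)\ge tJ(s)$. So the injective map
$y\mapsto[x,y]_t$ multiplies $\mu$-measure by at least $t^n$. Using this once
from each end, the map $(x,y)\mapsto([x,y]_t,[x,y]_{t'})$ multiplies
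$\mu\otimes\mu$-measure by at least $(t'-t)^n$, for $t<t'$.

\medskip\noindent{\bf (B)} The measure $m$ satisfies the segment inequality of
Cheeger and Colding \cite{CC}. Indeed $J(y)\le2J(z)$ for $z\in[x,y]^+$, so for
$F\ge0$ integration along rays gives
\begin{equation}\label{eq:half}
\int_{B(x,R)}\Big(\int_{[x,y]^+}F\Big)dm(y)\le2^{n-1}R\int_{B(x,R)}F\,dm.
\end{equation}
If $d\le R$ on $Y\times Y'$, we apply this from both ends to get
\begin{equation}\label{eq:seg}
\int_{Y\times Y'}\Big(\int_{[x,y]}F\Big)dm\,dm
\le2^{n-1}R\,\big(m(Y)+m(Y')\big)\int F\,dm.
\end{equation}
Suppose instead that $m(x,2R)\le Km(x,R)$ for $x\in Y$. Then
$m(z,R)\le Km(x,R)$ for $z\in B(x,R)$. Applying (\ref{eq:half}) from both ends
to $F/m(\cdot,R)$, and using Fubini's theorem, we get
\begin{equation}\label{eq:loc}
\int_Y\frac1{m(x,R)}\int_{B(x,R)}\Big(F(y)+\frac1R\int_{[x,y]}F\Big)dm(y)\,dm(x)
\le CK\int F\,dm.
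\end{equation}

\medskip\noindent{\bf (C)} On a segment of $s$-length $S$ we have
$-1/(S-s)\le J_s/J\le1/s$. Since $(J_s/J)_s\le J_{ss}/J$, inequalities
(\ref{eq:R}) and (\ref{eq:J}) give, for $0<\tau\le\frac14$,
\begin{equation}\label{eq:myers}
\int_{\tau S}^{(1-\tau)S}\Big(w_s^2+\frac{\Lambda v}{u^2}\Big)ds\le\frac C{\tau S}.
\end{equation}
By the Schwarz inequality, $w$ varies by at most $C$ on $[\tau S,2\tau S]$, and
likewise at the other end. Call a pair {\it $\tau$-tame} if it has the form
$([x,y]_\tau,[x,y]_{1-\tau})$. Summing over dyadic intervals, we see that $v$
varies by a factor at most $\tau^{-C}$ on the segment joining a $\tau$-tame
pair. By (A), the pairs which are not $\tau$-tame have measure at most $2n\tau$.

\medskip\noindent{\bf (D)} For a function $f$ put
$\xi=\langle\nabla f,\nabla w\rangle$. Bochner's formula reads
\begin{equation}\label{eq:bochner}
\frac{\frac12L|\nabla f|^2-\langle\nabla f,\nabla Lf\rangle}v
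=|\nabla^2f|^2-2\xi\Delta f+(n-1)\xi^2+\cR(\nabla f,\nabla f).
\end{equation}
Integrate this against $v\,dm$, as in \cite{LX}. With
$Q=\nabla^2f+dw\otimes df-\xi\tilde g$ we find
$$\int(Lf)^2d\mu=\int v\Big(|Q|^2-|\nabla w|^2|\nabla f|^2+\xi^2
+\cR(\nabla f,\nabla f)\Big)dm.$$
Since $\kappa>1$, it follows from (\ref{eq:R}) that for all $f\in W^{2,2}$
\begin{equation}\label{eq:CZ}
\int v\left(|\nabla^2f|^2+|\nabla w|^2|\nabla f|^2\right)dm\le C\int(Lf)^2d\mu.
\end{equation}

\medskip\noindent{\bf (E)} A $1$-Lipschitz function $\psi$ can be regularised
without increasing its Lipschitz constant. Let $\beta$ be smooth with
$\beta'>0$ and $\beta(0)=0$. The equation $Lf=\beta(f-\psi)$ has a unique
solution, lying between $\min\psi$ and $\max\psi$. We claim that
$|\nabla f|\le1$. By uniform approximation and the comparison principle we may
take $\psi$ smooth. At a maximum of $|\nabla f|$ exceeding $1$, the left side of
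(\ref{eq:bochner}) is nonpositive. But there $\nabla^2f(\nabla f,\cdot)=0$, so
$|\nabla^2f|^2\ge(\Delta f)^2/(n-1)$ and the right side is positive. This
proves the claim.

For $\beta(z)=z/t$, the solution minimises
$\int|\nabla f|^2dm+t^{-1}\int(f-\psi)^2d\mu$. Hence
\begin{equation}\label{eq:res}
t^2\int(Lf)^2d\mu=\int(f-\psi)^2d\mu\le t\int|\nabla\psi|^2dm.
\end{equation}
Next suppose that $(L\psi)\mu$ is a measure, of total variation $\|L\psi\|$.
Testing $L(f-\psi)=\beta(f-\psi)-L\psi$ against approximations of the sign of
$f-\psi$ gives $\int|\beta(f-\psi)|d\mu\le\|L\psi\|$. Take
$\beta(z)=K\tanh(z/\epsilon)$ and let $\epsilon\to0$. Elliptic estimates and
Fatou's lemma give a $1$-Lipschitz $f\in C^1\cap W^{2,2}$ with
\begin{equation}\label{eq:obs}
|Lf|\le K,\qquad\mu\{f\ne\psi\}\le\|L\psi\|/K.
\end{equation}
Obstacle problems are used for a similar purpose in \cite{GM}.

\bigskip

We can now prove the main result.

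\begin{theorem}\label{th:1}
Let $n\ge3$ and $0\le\gamma<\frac{n-1}{n-2}$. There is a constant
$C=C(n,\gamma)$ with the following property. If $(M,g)$ is a compact Riemannian
$n$-manifold with $\gamma\Delta_g-\rho\le0$, then $\pi_1(M)$ has a normal
nilpotent subgroup of index at most $C$ and class at most $C$. Moreover every
subgroup of $\pi_1(M)$ is generated by at most $C$ elements.
\end{theorem}

\noindent{\bf Proof:} Replace $\gamma$ by $(\gamma+\kappa)/2$. If the inequality
does not become strict, the ground state is constant. Then $\rho\equiv0$ and the
result of \cite{KW} quoted above applies. So we assume $\gamma\Delta_g-\rho<0$.
Then $G=\pi_1(M)$ is finite by \cite{AX1}.

We lift $u$ to each covering space $N$ of $M$, and always normalise so that
$\mu(N)=1$. Everything above holds on $N$, with the same $\Lambda$. Sets and
functions invariant under a group of deck transformations will be identified
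with sets and functions on the quotient. Multiplying $u$ and then $g$ by
constants, which only changes $\Lambda$, we arrange that $v$ has median $1$ with
respect to $\mu$, and that the distance on the universal cover $\tilde M$ has
median $1$ with respect to $\mu\otimes\mu$.

\step{Step 1: bounds outside a set of small measure.}
Let $N$ be a covering space, and let $D\le1$ be the median of its distance
function. Choose $o\in N$ with $\mu(B(o,D))\ge\frac12$. We claim that for
$0<\tau\le\frac14$, all $x$ outside a set of $\mu$-measure $8n\tau$ satisfy
\begin{equation}\label{eq:bulk}
\tau^C\le v(x)\le\tau^{-C},\quad d(o,x)\le\tau^{-C}D,\quad
m(x,r)\ge\tau^Cr^n\ \hbox{ for }r\le1.
\end{equation}

By (C) we may assume that $(x,y)$ is $\tau$-tame for a set of $y$ of measure at
least $\frac34$. This set meets both $\{v\le1\}$ and $\{v\ge1\}$, which gives
the first bound. Its intersection $Y$ with $B(o,D)$ has measure at least
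$\frac14$, and $\tau^C\le v\le\tau^{-C}$ on the segments from $x$ to $Y$.
Suppose $R=d(o,x)\ge2D$. On each ray from $x$, the set $Y$ has $s$-length at
most $\tau^{-C}D$ and lies in $s\ge\tau^CR$. By concavity
$J(s)^{n-1}\le\frac ns\int_0^sJ^{n-1}$, so
$\frac14\le\mu(Y)\le\tau^{-C}D/R$. This is the second bound. For the third,
contract $Y$ into $B(x,r)$ by the map of (A), with $t=\tau^Cr$.

We also have, with a constant $C(R)$ depending on $n$, $\gamma$ and $R$,
\begin{equation}\label{eq:mass}
\int|\nabla u|^2dm\le C,\qquad m(o,R)\le C(R).
\end{equation}
Indeed, for a fixed small $\tau$ there is a $\tau$-tame pair in $\tilde M$ at
distance at least $1$, with $v\asymp1$ on its segment. So $\Lambda\le C$ by
(\ref{eq:myers}), and the first inequality follows from (\ref{eq:energy}). For
the second let $R\ge1$. Choose $Y\subset B(o,1)$ with $\mu(Y)\ge\frac14$ and
$v\asymp1$ on $Y$, and put $Y'=B(o,R)\cap\{u\ge K\}$. For large $K$, inequality
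(\ref{eq:seg}) with $F=|\nabla u|^2$ gives
$$K^2m(Y)m(Y')\le CR^2\big(m(Y)+m(Y')\big).$$
As $m(Y)\asymp1$, we get $m(Y')\le1$ when $K$ is a large multiple of $R$. On the
rest of the ball $v\le C(R)$, and (\ref{eq:mass}) follows.

\step{Step 2: volume doubling along many segments.}
Given constants $K_1,K_2$, call a point $x$ of a covering space $N'$ {\it good}
if
$$K_2^{-1}\le v(x)\le K_2,\qquad\mu(B(x,K_1))>\tfrac12,$$
$$m(x,2r)\le K_2\,m(x,r)\quad\hbox{for all }r\le100K_1.$$
The set $\Omega(N')$ of good points is invariant under all isometries preserving
$u$. By the second condition, these move a good point by at most $2K_1$.

We claim that $K_1,K_2\le C$ can be chosen as follows. For every normal covering
$N'\to N$ there is a set $\cP\subset N\times N$ of measure at least $\frac14$
such that
\begin{equation}\label{eq:P}
p,q\in B(o,CD),\quad d(p,q)\ge D,\quad[p,q]\subset\Omega(N')
\qquad\hbox{for }(p,q)\in\cP.
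\end{equation}
Here $o$ and $D$ belong to $N$, while $m(x,r)$ is measured in $N'$.

Fix a small $\tau$. Let $\cP_0$ consist of the $\tau$-tame pairs with
$d(p,q)\ge D$ such that $p$ and $q$ satisfy (\ref{eq:bulk}) in $N$, and some
lift of $p$ satisfies (\ref{eq:bulk}) in $N'$. This set has measure at least
$\frac13$. At the points $x$ of its segments we have $v\asymp1$, and
$\mu(B(x,K_1))>\frac12$ in $N'$ for a suitable $K_1$. Hence $m(x,R)\le C(R)$
there, by (\ref{eq:mass}). Let $U$ be a set of the form $\{c\le v\le C\}$
containing these segments. If $Z\subset U$ and $m(Z)\le Cr^2$ with $r\le1$, then
(\ref{eq:seg}) on $N$ shows that
\begin{equation}\label{eq:avoid}
\mu\otimes\mu\Big\{(p,q)\in\cP_0:\
\mathrm{length}([p,q]\cap Z)\ge\tfrac1{20}\min(r,D)\Big\}\le Cr.
\end{equation}

We apply this to two kinds of set. First, by (\ref{eq:bulk}) with $\tau=r^2$,
there is $b\le C$ such that $Z_r=\{x\in U:m(x,r)<r^b\}$ has measure at most
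$Cr^2$ for $r\le\frac12$. Second, put $K=\max(8\cdot160^n,10^{2b+1})$ and
$$Z'_r=\{x\in U:\ m(x,4r)\le Km(x,2r),\ \ m(x,2r)>Km(x,r/20)\}.$$
Let $x\in Z'_r$, and consider those $y\in B(x,2r)$ for which
$\frac12\le v/v(x)\le2$ on $[x,y]$. The map of (A) with $t=1/160$ sends them
into $B(x,r/20)$. So their $m$-measure is at most
$4\cdot160^nm(x,r/20)\le\frac12m(x,2r)$. For all other $y\in B(x,2r)$ we have
$\int_{[x,y]}|\nabla u|^2\ge c/r$. By (\ref{eq:loc}) and (\ref{eq:mass}),
therefore, $m(Z'_r)\le Cr^2$.

Let $\epsilon=10^{-j}$. Remove from $\cP_0$ the pairs in (\ref{eq:avoid}) for
$Z_{\epsilon^2/2}$, and for $Z'_r$ with $r=\epsilon,\epsilon/10,\dots$. They
have total measure at most $C\epsilon$, so for a large fixed $j$ the remaining
set $\cP$ has measure at least $\frac14$. Let $x$ lie on one of its segments.
Then $m(x,\epsilon^2)\ge(\epsilon^2/2)^b$, since otherwise
$U\cap B(x,\epsilon^2/2)\subset Z_{\epsilon^2/2}$. As $m(x,\epsilon)\le C$ and
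$j$ is large, the inequality
$$m(x,10r)\le Km(x,r)$$
holds for some $r$ among $\epsilon/10,\dots,\epsilon^2$. If it holds for a power
of ten $r\le\epsilon$, then it holds for $r/10$, since otherwise
$U\cap B(x,r/20)\subset Z'_r$. So $m$ is doubling at $x$ for all radii below
$\epsilon^2$. For larger radii use $m(x,\epsilon^2)\ge c$ and $m(x,R)\le C(R)$.
This proves (\ref{eq:P}).

\step{Step 3: one loop is short on a set of definite measure.}
Let $N'\to N$ be a normal covering with abelian deck group $A\ne1$. For $a\in A$
put $d_a(x)=d(x,ax)$, and put $\ell=\min_{a\ne1}d_a$. These are $2$-Lipschitz
functions on $N$. For $a\ne1$ and $r$ a power of two, let
$$E_{a,r}=\{x\in\Omega(N'):\ r/4\le\ell(x)\le d_a(x)\le2r\}.$$
We claim that
\begin{equation}\label{eq:atom}
\sum_{a,r}\mu(E_{a,r})\le C,\qquad\max_{a,r}\mu(E_{a,r})\ge c.
\end{equation}
A given point $x$ allows at most four values of $r$. For each of them the balls
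$B(ax,r/10)$ with $x\in E_{a,r}$ are disjoint, have equal measure and lie in
$B(x,3r)$. Doubling bounds their number, which gives the first inequality. For
the second it is then enough to show that $\sum\mu(E_{a,r})^2\ge c$.

We first construct vector fields tangent to the segments of $\cP$. Since
$v\asymp1$ on them, $d(p,\cdot)\asymp D$ on $[p,q]^+$. Choose a smooth $\chi$
with $0\le\chi'\le1$ and $|\chi''|\le C/D$, such that $\chi'=1$ on this range of
distances and $\chi'$ is supported in $[cD,CD]$. Put $\psi_p=\chi(d(p,\cdot))$
on $N$. By (A),
$$L\psi_p(x)\le\frac CD\left(\frac{d(p,x)}{S(p,x)}+v(x)\right)1_{B(p,CD)}(x).$$
Now $d(p,x)/S(p,x)=\int_0^1v([p,x]_t)\,dt$. Use the map of (A) in $x$ when
$t\ge\frac12$, and in $p$ when $t\le\frac12$. Since $L\psi_p$ has total integral
zero, we obtain
$$\int_{B(o,CD)}\|L\psi_p\|\,d\mu(p)\le\frac CD\,m(B(o,C))\le\frac CD.$$
So there is a set of points $p$, of measure at least $\frac1{16}$, for which
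$\|L\psi_p\|\le C/D$ and $\mu\{q:(p,q)\in\cP\}\ge\frac18$. Fix such a $p$.

Apply (\ref{eq:obs}) to $\psi_p$, with $K$ a large multiple of $1/D$. By (A),
there is a set $Y$ of points $q$, with $\mu(Y)\ge\frac1{16}$, for which
$(p,q)\in\cP$ and $f=\psi_p$ at both ends of $[p,q]^+$. Along this segment
$\psi_p$ increases at unit speed, while $|\nabla f|\le1$. So $\nabla f$ is the
unit tangent of $[p,q]^+$ at each of its points. The same is true of
$X=\min(1,K_2v)\nabla f$. Put $H=|\nabla X|+|\mathrm{div}_mX|$, where
$\mathrm{div}_m$ is the divergence with respect to $m$. By (\ref{eq:CZ}),
$$\|H\|_{L^2(m)}\le C/D.$$

Next we measure how the functions $d_a$ change along $X$. Lift $X$ to $N'$ and
define there
$$k(x,y)=\Big(1-\frac{d(x,y)}r\Big)_+,\qquad F_{a,r}(x)=\int k(x,y)k(ax,y)\,dm(y),$$
$$\Psi_r(x)=\frac1{m(x,r)}\int_{B(x,r)}\Big(H(y)+\frac1r\int_{[x,y]}H\Big)dm(y).$$
The derivative of $d(x,y)$ along $X$ in both variables is bounded in absolute
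value by $\int_{[x,y]}|\nabla X|$, for almost every pair. As $X$ is
$A$-invariant, integration by parts in $y$ gives
$|XF_{a,r}|\le2m(x,r)\Psi_r$ almost everywhere, for every $a\in A$. We have
$F_{a,r}\le F_{1,r}$, and $F_{1,r}\asymp m(x,r)$ at good points when
$r\le8K_1$. At such points the quotient $\theta_{a,r}=F_{a,r}/F_{1,r}$ therefore
satisfies
\begin{equation}\label{eq:theta}
|X\theta_{a,r}|\le C\Psi_r,\qquad
\theta_{a,r}\ge c\ \hbox{ if }d_a\le r/2,\qquad
\theta_{a,r}=0\ \hbox{ if }d_a\ge2r.
\end{equation}

Put $\Omega_r=\{x\in\Omega(N'):r/4\le\ell\le2r\}$, which is empty for $r>8K_1$,
and $\Psi=\sum_r\Psi_r1_{\Omega_r}$. Choose a maximal $r/10$-separated set in
each $\Omega_r$. Denote all the chosen points by $x_i$ and their scales by
$r_i$. The balls $B_i=B(x_i,r_i/30)$ have bounded overlap, since those of one
scale are disjoint and $\ell\asymp r_i$ on $B_i$. Their union has $m$-measure at
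most $C$, by (\ref{eq:mass}). Let $H^*(z)$ be the largest average of $H$ over a
ball $B(x_i,2r_i)$ containing $z$. The centres are good, so Vitali's covering
lemma and interpolation give $\|H^*\|_{L^2(m)}\le C\|H\|_{L^2(m)}$. Apply
(\ref{eq:loc}) on each $\Omega_r$, with $H$ restricted to the $r$-neighbourhood
of $\Omega_r$. We obtain
$$\int\Psi\,dm\le C\sum_i\int_{B(x_i,2r_i)}H\,dm
\le C\sum_i\int_{B_i}H^*dm\le\frac CD.$$
By (\ref{eq:half}), then, $\int_{[p,q]^+}\Psi\le C$ for half of the points
$q\in Y$. We may also assume that (\ref{eq:theta}) holds almost everywhere on
these segments.

Cut such a segment $[p,q]^+$ into $j$ pieces of equal $s$-length, and take a
piece $I$ with $\int_I\Psi\le C/j$. Let $x_0$ minimise $\ell$ on $I$. Choose
$a\ne1$ with $d_a(x_0)=\ell(x_0)$, and a power of two $r$ with
$r/4<\ell(x_0)\le r/2$. Then $\theta_{a,r}(x_0)\ge c$. As we move along $I$ from
$x_0$, we stay in $E_{a,r}\subset\Omega_r$ as long as $\theta_{a,r}>0$. During
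this time $\theta_{a,r}$ changes by at most $C/j$, by (\ref{eq:theta}). For a
large fixed $j$ it follows that $I\subset E_{a,r}$.

Thus, for a set of pairs $(p,q)$ of measure at least $c$, one of the $j$ pieces
has both ends in a single $E_{a,r}$. By the last statement of (A), the set
$\bigcup E_{a,r}\times E_{a,r}$ has measure at least $c$. This proves
(\ref{eq:atom}).

\step{Step 4: there are boundedly many scales.}
Let $\Gamma\subset G$ be a subgroup, and let $A_0\subset A$ be normal subgroups
of $\Gamma$ with $A/A_0$ abelian. We claim:

\begin{quote}
$(*)$ There is a chain $A_0\subset A_1\subset\dots\subset A_T=A$ of normal
subgroups of $\Gamma$, with $T\le C$, such that each $A_j/A_{j-1}$ is generated
by a $\Gamma$-conjugacy class of at most $C$ elements.
\end{quote}

Put $N=\tilde M/A$ and $N_j=\tilde M/A_j$. If $A_{j-1}\ne A$, apply Step 3 to
$N_{j-1}\to N$. It gives $1\ne a_j\in A/A_{j-1}$, a scale $r_j\le C$ and a set
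$E_j=E_{a_j,r_j}$ with $\mu(E_j)\ge c$. The group $\Gamma$ acts on $N_{j-1}$, and
$b\in\Gamma$ carries $E_{a,r}$ to $E_{bab^{-1},r}$. So $a_j$ has at most $C$
conjugates, by (\ref{eq:atom}). Let these generate $A_j/A_{j-1}$. It remains to
bound the length $T$ of the chain.

Some point $x\in N$ lies in at least $cT$ of the sets $E_j$. Keep only these
indices, and let $i$ be one of them. The elements $a_j$ with $j>i$ have distinct
representatives in $A/A_{i-1}$ which move a lift of $x$ by at most $2r_j$. The
orbit of this lift in $N_{i-1}$ is $r_i/4$-separated. By doubling, at most
$C(K)$ of the indices $j>i$ have $r_j\le Kr_i$. Hence, if $T$ is large in terms
of $k$ and $K$, we can select $k$ indices such that
\begin{equation}\label{eq:sep}
Kr_i\le r_j\le C/K\quad\hbox{for all selected }i<j.
\end{equation}
We show that this is impossible for suitable $k,K\le C$.

For each selected $j$ we define a measure $\nu_j$ on segments of $N_{j-1}$ with
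a marked point. Choose $p\in E_j$ according to $m$, and choose $q$ in
$B(a_jp,r_j/100)$ according to normalised $m$. The length $l$ of $[p,q]$ lies
between $r_j/5$ and $3r_j$. Keep only the segments on which
$\frac12\le v/v(p)\le2$. By (\ref{eq:loc}) and (\ref{eq:mass}) this discards
mass at most $Cr_j^2$, so for large $K$ the mass remains at least $c$. Finally
mark a point $z$ uniformly in the middle third of the segment, and let $e$ be
the unit tangent at $z$. Two estimates hold for $F\ge0$. By (\ref{eq:loc}),
\begin{equation}\label{eq:occ}
\int\Big(\frac1l\int_{[p,q]}F\Big)d\nu_j\le C\int F\,dm.
\end{equation}
On the part $[p,q]'$ of the segment at distance at least $l/6$ from $p$, we have
$J\ge J(q)/24$. So for each fixed $p$, as in (\ref{eq:half}),
\begin{equation}\label{eq:occp}
\int\Big(\frac1l\int_{[p,q]'}F\Big)d\nu_j(q\,|\,p)\le\frac C{m(p,3r_j)}\int F\,dm.
\end{equation}
Since $v\asymp1$ on the segments, $dm$ can be replaced by $d\mu$ or by $v\,dm$
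on the right of both estimates.

Divide the unit tangent bundle of $N$ measurably into at most $C$ sets $\Sigma$,
each of diameter at most $\frac14$ in every fibre. Let $\omega_j(z,\Sigma)$ be
the $\mu$-density of the marked point on the event $e\in\Sigma$. As $\nu_j$ is
$A$-invariant, this is a function on $N$. We have
$\sum_\Sigma\int\omega_j\,d\mu\ge c$, and $\omega_j\le C$ by (\ref{eq:occ}).
Apply the Schwarz inequality to $\sum_j\omega_j$. For a large fixed $k$,
independent of $K$, it gives selected indices $i<j$ with
\begin{equation}\label{eq:overlap}
\sum_\Sigma\int\omega_i\omega_j\,d\mu\ge c.
\end{equation}

We now work on $N_{j-1}$. For $p\in E_j$ let $f_p$ be the $1$-Lipschitz function
given by (\ref{eq:res}), with $\psi=\min(d(p,\cdot),3r_j)$ and
$t=\epsilon^2r_j^2$. Using also (\ref{eq:CZ}),
$$\int(f_p-\psi)^2d\mu\le\epsilon^2r_j^2\,m(p,3r_j),\qquad
\int v|\nabla^2f_p|^2dm\le\frac{C\,m(p,3r_j)}{\epsilon^2r_j^2}.$$
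The function $\psi-f_p$ is nondecreasing along $[p,q]$. So its increase over the
middle third is at most $\frac6l\int_{[p,q]'}|\psi-f_p|$, and (\ref{eq:occp})
gives
$$\int\big(1-\langle\nabla f_p(z),e\rangle\big)d\nu_j\le C\epsilon.$$
The integrand is nonnegative. For a small fixed $\epsilon$, therefore,
(\ref{eq:overlap}) remains true when $\nu_j$ is restricted to the event
$\langle\nabla f_p(z),e\rangle\ge\frac34$. On this event
$\langle\nabla f_p(z),e'\rangle\ge\frac12$ for all $e'$ at $z$ in the same
$\Sigma$ as $e$. Project $\nu_i$ to $N_{j-1}$, and bound the restricted density
by (\ref{eq:occp}). We obtain
\begin{equation}\label{eq:lower}
\int_{E_j}\nu_i\big\{\langle\nabla f_p(z),e\rangle\ge\tfrac12\big\}\,
\frac{dm(p)}{m(p,3r_j)}\ge c.
\end{equation}

On the other hand $a_i$ acts trivially on $N_{j-1}$. So a segment of $\nu_i$
projects to a geodesic whose ends are at most $r_i/100$ apart, and the mean of
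the derivative of $f_p$ along it is at most $\frac1{20}$. If this derivative is
at least $\frac12$ at the marked point, the mean of $|\nabla^2f_p|^2$ along the
geodesic is at least $c/r_i^2$. By (\ref{eq:occ}),
$$\nu_i\big\{\langle\nabla f_p(z),e\rangle\ge\tfrac12\big\}
\le Cr_i^2\int v|\nabla^2f_p|^2dm\le C\,\frac{r_i^2}{r_j^2}\,m(p,3r_j).$$
As $m(E_j)\le C$, inequality (\ref{eq:lower}) gives $r_j\le Cr_i$. This
contradicts (\ref{eq:sep}) for a large fixed $K$, and $(*)$ is proved.

\step{Step 5: the structure of $G$.}
By $(*)$, the group $A/A_0$ has at most $C$ generators, and a normal subgroup of
$\Gamma$ of index at most $C$ acts trivially on all the factors of the chain.

Next let $W=A/A_0$ be a nonabelian simple quotient of a subgroup of $G$. It acts
freely on $\tilde M/A_0$, which has a good point $x$ by Step 2. Put
$R=\max_{a\in W}d(x,ax)\le2K_1$ and $Z=\{a:d(x,ax)\le R/4\}$. By doubling, the
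orbit of $x$ is covered by $C$ balls of radius $R/4$ centred on it. So
$|Z|\ge|W|/C$, while $Z^3\ne W$. A theorem of Gowers \cite{Go}, in the form
given in \cite{NP}, says that $Z^3=W$ whenever $|Z|>|W|/k^{1/3}$, where $k$ is
the least degree of a nontrivial complex representation of $W$. Hence $k\le C$.
By Jordan's theorem a finite subgroup of $GL_k(\mathbb C)$ has a normal abelian
subgroup of index bounded in terms of $k$. So $|W|\le C$.

We finish with standard facts on finite groups, for which see \cite{Is}. Let $F$
be the Fitting subgroup of $G$ and $E$ its layer. The centraliser of $FE$ lies in
$F$. The group $E$ is perfect, and its quotient $\bar E$ by its centre is a
product of nonabelian simple groups. These have bounded order. Their number is
bounded too, since abelian subgroups of $\bar E$ have at most $C$ generators. So
$|\bar E|\le C$.

There is therefore a normal subgroup $G_1\subset G$ of index at most $C$ which
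acts trivially on $\bar E$, and on the factors of the chain $(*)$ for $F/[F,F]$.
It centralises $E$, as $E$ is perfect. The lower central factors of $F$ are
quotients of tensor powers of $F/[F,F]$, so $G_1$ also acts trivially on the
factors of a $G$-invariant series of $F$. By Kaloujnine's theorem, a group of
automorphisms acting trivially on the factors of a series of normal subgroups of
length $T$ is nilpotent of class less than $T$. Thus $G_1$ is nilpotent modulo
the centraliser of $F$ in $G_1$. This centraliser lies in $F$, and so it has a
series with factors central in $G_1$. Hence $G_1$ is nilpotent, and
$[G:F]\le C$.

Let $A$ be a maximal abelian normal subgroup of $F$. As $F$ is nilpotent, $A$ is
its own centraliser in $F$. Apply $(*)$ with $\Gamma=F$ and $A_0=1$. The
subgroup $F_1\subset F$ acting trivially on all the factors has index at most
$C$, and $F_1/A$ has class at most $T$. So $F_1$ has class at most $2T$. The
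intersection of its conjugates in $G$ is the required subgroup.

Finally, generators of $F/[F,F]$ lift to generators of the nilpotent group $F$,
so $G$ has at most $C$ generators. The same holds for its subgroups, which are
the fundamental groups of the covering spaces of $M$. \eop

\bigskip

The theorem is false for $\gamma>\frac{n-1}{n-2}$, because any connected sum of
copies of $S^{n-1}\times S^1$ then has a metric with $\gamma\Delta-\rho<0$
\cite{AX2}. Nor can ``nilpotent'' be replaced by ``abelian'', even for $\Ric>0$
\cite{BNS}. We have not decided whether $C(n,\gamma)$ stays bounded as
$\gamma\to\frac{n-1}{n-2}$, and our bound on the class is weaker than the bound
$n$ of \cite{KW}.

In each dimension $n\ge4$ every finite group is the fundamental group of a
compact manifold. Taking $\gamma=1$, we see that finiteness of $\pi_1$ is far
from sufficient for the existence of a metric with $\Delta-\rho<0$.

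\begin{corollary}
Let $n\ge3$. If $M$ is a compact $n$-manifold with $\Delta-\rho\le0$, then
$\dim H_1(M;\mathbb F_p)\le C(n)$ for every prime $p$. Only finitely many
nonabelian finite simple groups, and only finitely many of the groups
$\mathbb F_p\rtimes\mathbb F_p^*$, are fundamental groups of such manifolds.
\end{corollary}

\noindent{\bf Proof:} The first statement follows from the bound on the number
of generators. A normal nilpotent subgroup of a nonabelian simple group is
trivial, and one of $\mathbb F_p\rtimes\mathbb F_p^*$ has index at least $p-1$.
So the second also follows from Theorem \ref{th:1}. \eop

\bigskip

The bi-Ricci curvature of Shen and Ye \cite{SY} is
$\Ric(e,e)+\Ric(e',e')-\sec(e,e')$, for orthonormal $e,e'$. Their observation on
stable hypersurfaces turns Theorem \ref{th:1} into an obstruction for this
curvature.

\begin{corollary}
Let $n\ge3$, and let $\Sigma^n$ be a compact two-sided stable minimal
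hypersurface in a manifold of nonnegative bi-Ricci curvature. Then
$\pi_1(\Sigma)$ satisfies the conclusion of Theorem \ref{th:1} with $C=C(n)$. If
$n\le6$, so does $\pi_1(Y)$ for every compact oriented $Y^n$ with finite
fundamental group such that $S^1\times Y$ has a metric of nonnegative bi-Ricci
curvature.
\end{corollary}

\noindent{\bf Proof:} Let $\nu$ be the unit normal, $\mathrm{II}$ the second
fundamental form, and $P=|\mathrm{II}|^2+\Ric(\nu,\nu)$. Stability says that
$\Delta+P\le0$ on $\Sigma$, and the Gauss equation gives $\rho\ge-P$. So
$\Delta-\rho\le0$ and Theorem \ref{th:1} applies.

For the second statement, minimise area in the generator of
$H_n(S^1\times Y)=\mathbb Z$. For $n\le6$ the minimiser is smooth and embedded.
Take a component $\Sigma$ which is not null-homologous. It does not separate, so
some loop crosses it exactly once, and it represents a generator. Its projection
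to $Y$ has degree $\pm1$. Hence $\pi_1(Y)$ is a quotient of $\pi_1(\Sigma)$. \eop

\end{document}
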